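\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newcommand{\co}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\vep}{\varepsilon}
\newcommand{\rea}{{\rm Re}\,}
\DeclareMathOperator{\ospan}{\overline{Span}}
\DeclareMathOperator{\spa}{Span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\sloppy
\title[Approximate spectral synthesis]
{Approximate spectral synthesis in Hilbert spaces of analytic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the problem of strong approximate spectral synthesis in weighted Bergman spaces in the disc, in Fock-type spaces and in de Branges spaces. That is, we describe the subspaces whose orthogonal projections are strong limits of projections onto subspaces defined by finitely many zeros. In a Bergman space with an arbitrary weight, the nonzero limits are exactly the shift invariant subspaces of index one. In the spaces of entire functions, the limits are exactly the subspaces closed under division by zeros. For Bergman and Hardy spaces in several variables, every singly generated submodule is such a limit, and in infinite multiplicity every submodule is. The same method gives a criterion for exact synthesis: an $M$-basis in a Hilbert space is strong if and only if the Parseval identity holds whenever its series converges absolutely.
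\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Exact and approximate spectral synthesis}

Let $\hh$ be a separable Hilbert space of functions on a set $X$ with reproducing kernels $k_x$, $x\in X$. For $Z\subset X$ put
$$
I(Z)=\{f\in\hh:\ f|_Z=0\}=\{k_x:\ x\in Z\}^\perp,
$$
and let $P_Z$ be the orthogonal projection onto $I(Z)$. The kernels are eigenvectors of the adjoints of multiplication operators. In de Branges spaces they also model the eigenvectors of rank one perturbations of selfadjoint operators \cite{by}. In both settings, spectral synthesis is the statement that an invariant subspace can be recovered from the eigenvectors it contains.

This statement is rarely true. Baranov, Belov and Borichev showed that it fails for systems of exponentials \cite{bbb1}. In \cite{bbb2} they proved that it holds for all $M$-bases of kernels only in two special classes of de Branges spaces, and that its defect may be infinite. For the backward shift it fails already in the Hardy space $H^2$, because of singular inner functions.

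In $H^2$ there is a good substitute. Every inner function is a limit of finite Blaschke products, and so every invariant subspace is a limit of subspaces $I(Z)$ with finite $Z$ (see \cite{dss}). Nikolski \cite{nik} asked how far such {\it approximate spectral synthesis} extends to spaces which have no inner-outer factorization. We study its strongest form.
\medskip
\\
{\bf Definition.} A closed subspace $M\subset\hh$ is {\it approximable} if there are finite sets $Z_n\subset X$ such that $P_{Z_n}$ converges strongly to the orthogonal projection onto $M$.
\medskip

Thus the vectors of $M$ are approximated from $I(Z_n)$, and at the same time the vectors of $M^\perp$ are approximated from $\spa\{k_x: x\in Z_n\}$.

The closest earlier work is due to Shimorin \cite{sh1}. He proved that the inner functions of the classical Bergman space $A^2$ are limits of finite zero divisors, and he obtained a weak (one-sided) form of approximate synthesis in $A^2$. To our knowledge, the strong form, that is, convergence of the projections, has remained open even in $A^2$.

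\subsection{Description of approximable subspaces in the disc and in the plane}
\label{setting}

Let $\Omega$ be the unit disc $\D$ or the plane $\co$, and let $\hh$ be a reproducing kernel Hilbert space of holomorphic functions on $X=\Omega$. We assume that
\begin{itemize}
\item $\|f\|^2=\int_\Omega|f|^2d\mu$, where $\mu$ is a positive Borel measure, finite on compact subsets of $\Omega$;
\item if $f\in\hh$ and $f(\lambda)=0$, then $f/(z-\lambda)\in\hh$;
\item if $\Omega=\D$, then $z\hh\subset\hh$.
\end{itemize}
This covers Bergman and Fock-type spaces with arbitrary, not necessarily radial, weights. It also covers the de Branges spaces $\hh(E)$ for which $E$ has no real zeros. We do not assume that the polynomials are dense in $\hh$, or that they belong to $\hh$.

A subspace $M$ has the {\it division property} if
\begin{equation}
\label{div}
\frac{f(\lambda)g-g(\lambda)f}{z-\lambda}\in M,\qquad f,g\in M,\quad \lambda\in\Omega.
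\end{equation}
Equivalently, $f/(z-\lambda)\in M$ whenever $f\in M$, $f(\lambda)=0$ and $\lambda$ is not a common zero of $M$. Such subspaces are also called nearly invariant.

The next notion makes sense on any set $X$. A linear subspace $L\subset\hh$, not necessarily closed, is {\it solid} if
$$
g\in\hh,\quad f_1,\dots,f_k\in L,\quad |g|\le|f_1|+\dots+|f_k|\ \text{ on } X
\quad\Longrightarrow\quad g\in L.
$$

\begin{theorem}
\label{main}
Let $\hh$ be as above and let $M\subset\hh$ be a closed subspace. The following conditions are equivalent\textup:

{\rm (i)} $M$ is approximable\textup;

{\rm (ii)} $M$ is solid\textup;

{\rm (iii)} $M$ has the division property and, in the case $\Omega=\D$, $zM\subset M$.

\noindent
In particular, for $\Omega=\D$, a nonzero shift invariant subspace $M$ is approximable if and only if it has index one, $\dim(M\ominus zM)=1$.
\end{theorem}

The Bergman space has invariant subspaces of every index \cite{abfp}. The theorem says that the index is the only obstruction to approximation, for every weight. It follows that the reproducing kernel of a subspace of index one is a pointwise limit of the kernels of subspaces $I(Z)$ with finite $Z$. Hence every non-strict inequality between finitely many values of the kernel which holds for all finite zero sets holds for all subspaces of index one.

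For $\Omega=\co$ the theorem applies to the nearly invariant subspaces of Fock-type spaces studied in \cite{abbh}. It also applies to all invariant subspaces of the model operators of \cite{by,bbb2}, including those for which synthesis fails with infinite defect (Remark \ref{model}). For de Branges subspaces, representations by majorization in the spirit of (ii) were found by Baranov and Woracek \cite{bw}.

\subsection{Arbitrary spaces with a reproducing kernel}

The implication (ii)$\Longrightarrow$(i) does not depend on analyticity.

\begin{theorem}
\label{solid}
In any separable reproducing kernel Hilbert space, the closure of a solid subspace is approximable.
\end{theorem}

The proof does not locate the zeros. We first replace the condition $f|_Z=0$ by a penalty $\sum_x w(x)|f(x)|^2$. The problem then becomes convex in $w$, and the minimax theorem solves it. We then show that a penalty always acts as an average of zero sets, so that one of these sets does at least as well.

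\subsection{Several variables and multiple shifts}

Let now $\hh\ne\{0\}$ be a reproducing kernel Hilbert space of holomorphic functions in a domain $\Omega\subset\co^d$, and suppose that $H^\infty(\Omega)\hh\subset\hh$. Examples are the weighted Bergman spaces of any domain and the Hardy spaces of the ball and of the polydisc.

For $1\le n\le\infty$, where $\co^\infty=\ell^2$, we regard $f\in\hh\otimes\co^n$ as the function $(z,v)\mapsto\langle f(z),v\rangle$ on $X=\Omega\times\co^n$. The kernels are the vectors $k_z\otimes v$, which are joint eigenvectors of the adjoint multipliers. A {\it submodule} is a closed subspace invariant under multiplication by $H^\infty(\Omega)$.

\begin{theorem}
\label{several}
Every submodule of $\hh\otimes\co^n$ generated by at most $n$ elements is approximable. In particular, every singly generated submodule of $\hh$ and every submodule of $\hh\otimes\ell^2$ are approximable.
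\end{theorem}

For the classical Bergman space this leads to a complete answer in every multiplicity.

\begin{corollary}
\label{index}
A closed shift invariant subspace $M\subset A^2\otimes\co^n$ is approximable if and only if $\dim(M\ominus zM)\le n$.
\end{corollary}

So an invariant subspace $M\subset A^2$ of index $n>1$ is not approximable in $A^2$, but $M\oplus\{0\}$ is approximable in $A^2\otimes\co^n$.

\subsection{Strong $M$-bases}

We return to exact synthesis. Let $\{x_n\}_{n\in\NN}$ be an {\it $M$-basis} in a Hilbert space $H$, that is, a complete and minimal system whose biorthogonal system $\{\tilde x_n\}$ is also complete. It is {\it strong} if $f\in\ospan\{(f,\tilde x_n)x_n\}$ for every $f\in H$. Equivalently,
\begin{equation}
\label{strong}
\{\tilde x_n:\ n\in Z\}^\perp=\ospan\{x_n:\ n\notin Z\}\qquad\text{for every } Z\subset\NN.
\end{equation}
By a theorem of Markus \cite{markus}, this is the spectral synthesis property of an injective compact operator with eigenvectors $x_n$ and simple eigenvalues.

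\begin{theorem}
\label{parseval}
For an $M$-basis $\{x_n\}$ in $H$, the following conditions are equivalent\textup:

{\rm (i)} $\{x_n\}$ is a strong $M$-basis\textup;

{\rm (ii)} for any numbers $w_n>0$, the system $\{x_n\}$ is complete in the Hilbert space
$$
H_w=\Big\{f\in H:\ \|f\|_w^2:=\|f\|^2+\sum_n w_n|(f,\tilde x_n)|^2<\infty\Big\};
$$

{\rm (iii)} for any $f,h\in H$, the identity
$$
(f,h)=\sum_n(f,\tilde x_n)(x_n,h)
$$
holds whenever the series converges absolutely\textup;

{\rm (iv)} every $f\in H$ is a limit of finite sums $\sum_n c_n(f,\tilde x_n)x_n$ with $|c_n|\le1$.
\end{theorem}

The counterexamples in \cite{bbb1,bbb2,bbk} consist of nonorthogonal vectors $f,h$ for which every term of the series in (iii) vanishes. To achieve this one has to make certain Cauchy transforms share infinitely many zeros, which is done there by fixed point arguments. By Theorem \ref{parseval}, an absolutely convergent series with a wrong sum is enough. In (iv) the multipliers must be allowed to depend on $f$: there are strong $M$-bases for which two vectors cannot be approximated with the same multipliers \cite{klp}.

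Let us indicate the limits of these results. The method uses the Hilbert space structure, and we claim nothing for the spaces $A^p$, $p\neq2$. Theorem \ref{parseval} removes the partitions from the synthesis problem, but for systems of kernels it is not an explicit condition on the generating function.
\medskip

{\bf Organization of the paper.} Section \ref{prelim} contains the averaging lemma on which all the results rest. Theorem \ref{solid} is proved in Section \ref{secsolid} and Theorem \ref{main} in Section \ref{secmain}. Several variables are treated in Section \ref{secseveral}, and strong $M$-bases in Section \ref{secparseval}.
\smallskip

{\bf Notations.} Inner products are linear in the first argument. We write $\Pi_E$ for the orthogonal projection onto a closed subspace $E$, and $m$ for the area measure. The symbol $\lesssim$ denotes an inequality with an absolute constant.

\section{Preliminaries on weights and zero sets}
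\label{prelim}

In this section and the next, $\hh$ is any separable reproducing kernel Hilbert space on a set $X$. A {\it weight} is a function $w:X\to[0,\infty]$ with finite support. For a closed subspace $E\subset\hh$ and $u\in\hh$ put
\begin{equation}
\label{Phi}
\Phi_E(w,u)=\sup_{g\in E}\Big(2\rea(g,u)-\|g\|^2-\sum_x w(x)|g(x)|^2\Big),
\end{equation}
with the convention $\infty\cdot0=0$. This quantity increases with $E$ and decreases as $w$ increases. If $w=\infty$ on $Z$ and $w=0$ elsewhere, then
\begin{equation}
\label{vertex}
\Phi_E(w,u)=\|\Pi_{E\cap I(Z)}u\|^2.
\end{equation}

\begin{lemma}
\label{one}
Let $t=w(x)\in(0,\infty)$. Denote by $w^0$ and $w^\infty$ the weights obtained from $w$ by changing its value at $x$ to $0$ and to $\infty$. Then, for all $u\in\hh$,
\begin{equation}
\label{convex}
\Phi_E(w,u)=(1-p_E)\Phi_E(w^0,u)+p_E\Phi_E(w^\infty,u),
\end{equation}
where $p_E=tc_E/(1+tc_E)$ and $c_E=\Phi_E(w^0,k_x)$.
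\end{lemma}

\begin{proof}
Let $V$ be the space of those $g\in E$ which vanish wherever $w^0=\infty$. It is a Hilbert space with the inner product $[\cdot,\cdot]$ defined by
$$
[g,g]=\|g\|^2+\sum_{s\in X}w^0(s)|g(s)|^2.
$$
Choose $a,b\in V$ such that $(g,u)=[g,a]$ and $g(x)=[g,b]$ for $g\in V$. Then $c_E=[b,b]$. If $b=0$, the three values of $\Phi_E$ in \eqref{convex} coincide.

Otherwise put $e=b/\sqrt{c_E}$ and write $a=a'+\alpha e$ and $g=g'+\gamma e$, where $a'$ and $g'$ are orthogonal to $e$ in $V$. Then $g(x)=\gamma\sqrt{c_E}$, and the expression in \eqref{Phi} equals
$$
2\rea[g',a']-[g',g']+2\rea(\gamma\overline\alpha)-(1+tc_E)|\gamma|^2.
$$
Its supremum is $[a',a']+|\alpha|^2/(1+tc_E)$. The same computation gives $\Phi_E(w^0,u)=[a',a']+|\alpha|^2$ and $\Phi_E(w^\infty,u)=[a',a']$, and \eqref{convex} follows.
\end{proof}

\begin{lemma}
\label{average}
Let $w$ be a weight which vanishes outside a finite set $F$. There exist numbers $\pi_Z\ge0$, $Z\subset F$, with $\sum_Z\pi_Z=1$, such that for every $u\in\hh$ and every closed subspace $E\subset\hh$,
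\begin{align}
\label{mean}
\Phi_\hh(w,u)&=\sum_{Z\subset F}\pi_Z\|P_Zu\|^2,\\
\label{dom}
\Phi_E(w,u)&\ge\sum_{Z\subset F}\pi_Z\|\Pi_{E\cap I(Z)}u\|^2.
\end{align}
\end{lemma}

\begin{proof}
We use induction on the number of points where $0<w<\infty$. If there are no such points, we apply \eqref{vertex}.

Otherwise let $x$ be one of them and apply Lemma \ref{one}. The number $p=p_\hh$ depends neither on $u$ nor on $E$. Since $c_E\le c_\hh$, we have $p_E\le p$. Since also $\Phi_E(w^0,u)\ge\Phi_E(w^\infty,u)$, we get
$$
\Phi_E(w,u)\ge(1-p)\Phi_E(w^0,u)+p\,\Phi_E(w^\infty,u),
$$
with equality for $E=\hh$. It remains to put $\pi_Z=(1-p)\pi^0_Z+p\,\pi_Z^\infty$, where $\pi^0$ and $\pi^\infty$ are the numbers corresponding to $w^0$ and $w^\infty$.
\end{proof}

\begin{remark}
{\rm This lemma comes from the theory of determinantal processes. For a finite-valued weight one can take $\pi_Z$ proportional to the Gram determinant of the vectors $w(x)^{1/2}k_x$, $x\in Z$. Identity \eqref{mean} is then a known formula for the expected projection, used in numerical linear algebra (see, e.g., \cite{dkm}). Inequality \eqref{dom} is a counterpart of the stochastic domination of determinantal measures studied by Lyons \cite{lyons}. We use neither of these facts below.}
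\end{remark}

\section{Proof of Theorem \ref{solid}}
\label{secsolid}

For $\mathbf f=(f_1,\dots,f_k)\in\hh^k$ and $\mathbf y=(y_1,\dots,y_l)\in\hh^l$ put
$$
\delta(\mathbf f,\mathbf y)=\inf_{Z\text{ finite}}\Big(\sum_i\|f_i-P_Zf_i\|^2+\sum_j\|P_Zy_j\|^2\Big).
$$
We will use the following observation.
\smallskip

$(*)$ {\it Let $M$ be a closed subspace and let $L$ be a dense subset of $M$. If $\delta(\mathbf f,\mathbf y)=0$ for all finite families $\mathbf f$ in $L$ and $\mathbf y$ in $M^\perp$, then $M$ is approximable.}
\smallskip

Indeed, take sequences $\{f_i\}\subset L$ and $\{y_j\}\subset M^\perp$ which are dense in $M$ and in $M^\perp$. Choose $Z_n$ so that $\|f_i-P_{Z_n}f_i\|<1/n$ and $\|P_{Z_n}y_j\|<1/n$ for $i,j\le n$. Then $P_{Z_n}\to\Pi_M$ strongly.

\begin{proposition}
\label{key}
For any $\mathbf f$ and $\mathbf y$,
$$
\delta(\mathbf f,\mathbf y)\le\sup\sum_j\big(2\rea(g_j,y_j)-\|g_j\|^2\big),
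$$
where the supremum is taken over all $g_1,\dots,g_l\in\hh$ such that $\sum_j|g_j|^2\le\sum_i|f_i|^2$ on $X$.
\end{proposition}

\begin{proof}
Put $\rho=\sum_i|f_i|^2$, and let $\mathcal W$ be the convex cone of finite-valued weights. Fix $w\in\mathcal W$. Taking $g=u=f_i$ in \eqref{Phi}, we get
$$
\|f_i\|^2-\Phi_\hh(w,f_i)\le\sum_xw(x)|f_i(x)|^2.
$$
The numbers $\pi_Z$ in \eqref{mean} are the same for all vectors $u$. Hence
\begin{equation}
\label{step1}
\begin{aligned}
\delta(\mathbf f,\mathbf y)
&\le\sum_Z\pi_Z\Big(\sum_i\big(\|f_i\|^2-\|P_Zf_i\|^2\big)+\sum_j\|P_Zy_j\|^2\Big)\\
&\le\sum_xw(x)\rho(x)+\sum_j\Phi_\hh(w,y_j).
\end{aligned}
\end{equation}
The right-hand side equals $\sup_{\mathbf g\in\hh^l}\Lambda(w,\mathbf g)$, where
$$
\Lambda(w,\mathbf g)=\sum_xw(x)\Big(\rho(x)-\sum_j|g_j(x)|^2\Big)+\sum_j\big(2\rea(g_j,y_j)-\|g_j\|^2\big).
$$
If $\|g_j\|>2\|y_j\|$, then $\Lambda$ increases when $g_j$ is replaced by $0$. So we may restrict $\mathbf g$ to the weakly compact convex set $\mathcal K=\{\mathbf g:\ \|g_j\|\le2\|y_j\|,\ 1\le j\le l\}$.

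We apply the minimax theorem of Ky Fan \cite{fan}. It states that $\inf_w\max_{\mathbf g}=\max_{\mathbf g}\inf_w$ for a real function which is convex in $w$ on a convex set, and concave and upper semicontinuous in $\mathbf g$ on a compact convex set. Our function is affine in $w$. In $\mathbf g$ it is concave and weakly upper semicontinuous. Thus \eqref{step1} gives
$$
\delta(\mathbf f,\mathbf y)\le\max_{\mathbf g\in\mathcal K}\ \inf_{w\in\mathcal W}\Lambda(w,\mathbf g).
$$
If $\sum_j|g_j(x)|^2>\rho(x)$ at some point $x$, the infimum is $-\infty$. Otherwise it is attained at $w=0$, and the proposition follows.
\end{proof}

Now let $L$ be solid, $f_i\in L$ and $y_j\perp L$. The functions $g_j$ in Proposition \ref{key} satisfy $|g_j|\le\sum_i|f_i|$. So they belong to $L$, and $(g_j,y_j)=0$. Hence $\delta(\mathbf f,\mathbf y)=0$, and Theorem \ref{solid} follows from $(*)$.
\qed

\section{Proof of Theorem \ref{main}}
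\label{secmain}

Here $\hh$ is as in Subsection \ref{setting}. The implication (ii)$\Longrightarrow$(i) is contained in Theorem \ref{solid}. For the other two we need two lemmas.

\begin{lemma}
\label{bound}
For every compact set $K\subset\Omega$ there is $C_K$ such that $\|h/(z-\lambda)\|\le C_K\|h\|$ whenever $\lambda\in K$, $h\in\hh$ and $h(\lambda)=0$.
\end{lemma}

\begin{proof}
Choose $r>0$ so that the closed $r$-neighborhood $K'$ of $K$ lies in $\Omega$. By the uniform boundedness principle, $\max_{K'}|h|\le C\|h\|$. The function $|h(z)/(z-\lambda)|$ is at most $|h(z)|/r$ for $|z-\lambda|\ge r$. By the maximum principle, it is at most $C\|h\|/r$ for $|z-\lambda|<r$. It remains to integrate and to use that $\mu(K')<\infty$.
\end{proof}

For a finite complex measure $\nu$ on $\Omega$ put
$$
\mathcal C\nu(\lambda)=\int\frac{d\nu(z)}{z-\lambda}.
$$
This integral converges absolutely for $m$-almost all $\lambda$. For $n\ge3$ consider the annuli
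$$
A_n=\{1-2/n\le|\lambda|\le1-1/n\}\ \text{ if }\Omega=\D,\qquad
A_n=\{n\le|\lambda|\le2n\}\ \text{ if }\Omega=\co.
$$
Fix smooth functions $0\le\chi_n\le1$ which equal $1$ in the disc surrounded by $A_n$ and vanish outside the outer circle of $A_n$. We choose them so that $|\bar\partial\chi_n|\lesssim n$ if $\Omega=\D$, and $|\bar\partial\chi_n|\lesssim1/n$ if $\Omega=\co$.

\begin{lemma}
\label{cutoff}
Suppose that $\nu$ annihilates the polynomials if $\Omega=\D$, and the constants if $\Omega=\co$. Then $\int|\mathcal C\nu|\,|\bar\partial\chi_n|\,dm\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
By the hypothesis, $\mathcal C\nu(\lambda)=\int Q(z,\lambda)\,d\nu(z)$, where in the two cases, respectively,
$$
Q(z,\lambda)=\frac1{z-\lambda}+\frac{\overline\lambda}{1-\overline\lambda z}=\frac{1-|\lambda|^2}{(z-\lambda)(1-\overline\lambda z)},
\qquad
Q(z,\lambda)=\frac1{z-\lambda}+\frac1\lambda=\frac z{\lambda(z-\lambda)}.
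$$
Put $\kappa_n(z)=\int|Q(z,\lambda)|\,|\bar\partial\chi_n(\lambda)|\,dm(\lambda)$. The integral in the lemma is at most $\int\kappa_n\,d|\nu|$. So it suffices to show that the functions $\kappa_n$ are uniformly bounded and tend to $0$ at every point of $\Omega$.

If $\Omega=\co$, then
$$
\kappa_n(z)\lesssim\frac{|z|}{n^2}\int_{A_n}\frac{dm(\lambda)}{|z-\lambda|}\lesssim\min\Big(\frac{|z|}n,1\Big).
$$
If $\Omega=\D$, then
$$
\kappa_n(z)\lesssim\int_{A_n}\frac{dm(\lambda)}{|z-\lambda|\,|1-\overline\lambda z|},
$$
which tends to $0$ for each fixed $z\in\D$. For $\lambda\in A_n$ we have $|1-\overline\lambda z|\ge\max(|z-\lambda|,1/n)$. Moreover, the part of $A_n$ in a disc of radius $t\ge1/n$ has area $\lesssim t/n$. Therefore
$$
\kappa_n(z)\lesssim\int_{|z-\lambda|<1/n}\frac{n\,dm(\lambda)}{|z-\lambda|}+\sum_{j\ge0}\frac{2^j/n^2}{(2^j/n)^2}\lesssim1.
\qedhere
$$
\end{proof}

\subsection{Implication (i)$\Longrightarrow$(iii)}

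Every subspace $I(Z)$ satisfies \eqref{div}. Indeed, the quotient in \eqref{div} vanishes on $Z\setminus\{\lambda\}$, and it is identically zero if $\lambda\in Z$. By Lemma \ref{bound}, this quotient depends continuously on $f$ and $g$.

Suppose that $P_{Z_n}\to\Pi_M$ and $f,g\in M$. Applying \eqref{div} to $P_{Z_n}f$ and $P_{Z_n}g$ and passing to the limit, we obtain \eqref{div} for $f$ and $g$. If $\Omega=\D$, the inclusion $zI(Z_n)\subset I(Z_n)$ passes to the limit in the same way.

\subsection{Implication (iii)$\Longrightarrow$(ii)}

Let $f_1,\dots,f_k\in M$, $g\in\hh$ and $|g|\le\sum_i|f_i|$. We may assume that none of the functions $f_i$ is identically zero. Fix $y\in M^\perp$. We have to prove that $(g,y)=0$.
\smallskip

{\it Step 1.} Let $q_i=g/f_i$, and let $\Omega_i$ be the complement in $\Omega$ of the set of poles of $q_i$. These sets cover $\Omega$. Indeed, if $f_i$ has the smallest order of vanishing at a point $\lambda_0$ among $f_1,\dots,f_k$, then $q_i$ is bounded near $\lambda_0$. Put
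$$
R_i(\lambda)=\Big(\frac{g-q_i(\lambda)f_i}{z-\lambda},\,y\Big),\qquad\lambda\in\Omega_i.
$$
Functions of this type are a standard tool in the study of subspaces of index one, see \cite{arr}.

The vector in the inner product is locally bounded in $\lambda$ by Lemma \ref{bound}, and its value at each point $z$ is holomorphic in $\lambda$. Since the kernels span $\hh$, the function $R_i$ is holomorphic in $\Omega_i$. If $f_i(\lambda)f_j(\lambda)\neq0$, then by \eqref{div},
$$
R_i(\lambda)-R_j(\lambda)=\frac{g(\lambda)}{f_i(\lambda)f_j(\lambda)}\Big(\frac{f_i(\lambda)f_j-f_j(\lambda)f_i}{z-\lambda},\,y\Big)=0.
$$
So the functions $R_i$ are restrictions of a single function $R$, holomorphic in $\Omega$.
\smallskip

{\it Step 2.} Consider the finite measures $\nu_0=g\overline y\,\mu$ and $\nu_i=f_i\overline y\,\mu$, $1\le i\le k$. For almost all $\lambda$ and for every $i\ge1$,
$$
R(\lambda)=\mathcal C\nu_0(\lambda)-q_i(\lambda)\,\mathcal C\nu_i(\lambda).
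$$
At a given point $\lambda$ choose $i$ for which $|f_i(\lambda)|$ is maximal. Then $|q_i(\lambda)|\le k$. Hence
\begin{equation}
\label{Rest}
|\mathcal C\nu_0-R|\le k\sum_{i=1}^k|\mathcal C\nu_i|\qquad\text{almost everywhere in }\Omega.
\end{equation}

{\it Step 3.} By the Cauchy--Pompeiu formula and Fubini's theorem,
$$
\int\mathcal C\nu_0\,\bar\partial\chi_n\,dm=\pi\int\chi_n\,d\nu_0.
$$
On the other hand, $\int R\,\bar\partial\chi_n\,dm=0$, since $R$ is holomorphic. By \eqref{Rest},
$$
\pi\Big|\int\chi_n\,d\nu_0\Big|\le k\sum_{i=1}^k\int|\mathcal C\nu_i|\,|\bar\partial\chi_n|\,dm.
$$
The measures $\nu_1,\dots,\nu_k$ satisfy the hypothesis of Lemma \ref{cutoff}, because $y\perp M$ and, in the case of the disc, $zM\subset M$. Letting $n\to\infty$, we get $(g,y)=\nu_0(\Omega)=0$.

\subsection{The index}

It remains to recall why, for $\Omega=\D$ and a nonzero invariant subspace $M$, the division property means index one (this is due to Richter \cite{richter}). By Lemma \ref{bound}, multiplication by $z-\lambda$ is bounded below for $\lambda\in\D$. By the stability of the semi-Fredholm index, the codimension of $(z-\lambda)M$ in $M$ does not depend on $\lambda\in\D$. If $\lambda$ is not a common zero of $M$, this codimension equals one exactly when $(z-\lambda)M=\{f\in M:f(\lambda)=0\}$. This completes the proof of Theorem \ref{main}.
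\qed

\begin{remark}
\label{model}
{\rm The model operator of \cite{by,bbb2} acts in a de Branges space and is determined by an entire function $G$. Its resolvent is
$$
f\mapsto\frac{f-f(\lambda)G/G(\lambda)}{z-\lambda},\qquad G(\lambda)\neq0.
$$
A closed subspace invariant under these operators satisfies \eqref{div} whenever $G(\lambda)\ne0$. The quotient in \eqref{div} is weakly continuous in $\lambda$, so \eqref{div} holds for all $\lambda$. Hence the subspace is approximable. We do not claim that the sets $Z_n$ can be chosen among the zeros of $G$.}
\end{remark}

\section{Submodules in several variables}
\label{secseveral}

\begin{proof}[Proof of Theorem \ref{several}]
By the closed graph theorem, $\|qh\|\le C_0\|q\|_\infty\|h\|$ for $q\in H^\infty(\Omega)$ and $h\in\hh$. Let $M$ be the submodule and let $y_1,\dots,y_l\in M^\perp$. By $(*)$, it suffices to show that $\delta(\mathbf f,\mathbf y)=0$ for every finite family of the form
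$$
f_\alpha=\sum_{i=1}^kp_{\alpha i}\varphi_i,\qquad p_{\alpha i}\in H^\infty(\Omega),
$$
where $\varphi_1,\dots,\varphi_k\in M$, $k\le n$ and $k<\infty$.

We perturb the generators so that their values become linearly independent at most points. Fix $h\in\hh$ and $z_0\in\Omega$ with $h(z_0)\ne0$, and let $e_1,\dots,e_k$ be orthonormal vectors in $\co^n$. Put
$$
\varphi_i^\vep=\varphi_i+\vep he_i,\qquad f_\alpha^\vep=\sum_ip_{\alpha i}\varphi_i^\vep,\qquad
D_\vep(z)=\det\big(\langle\varphi_i^\vep(z),e_j\rangle\big)_{i,j=1}^k.
$$
Then $\|f^\vep_\alpha-f_\alpha\|=O(\vep)$. Also, $D_\vep(z_0)$ is a polynomial in $\vep$ with leading coefficient $h(z_0)^k$. So $D_\vep\not\equiv0$ for all sufficiently small $\vep>0$.

Let $g\in\hh\otimes\co^n$ satisfy $|g|^2\le\sum_\alpha|f^\vep_\alpha|^2$ on $X=\Omega\times\co^n$. Put $C^2=\sum_{\alpha,i}\|p_{\alpha i}\|_\infty^2$; this number does not depend on $\vep$. We have
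$$
|\langle g(z),v\rangle|^2\le C^2\sum_i|\langle\varphi_i^\vep(z),v\rangle|^2,\qquad z\in\Omega,\quad v\in\co^n.
$$
Therefore, for each $z$ there are numbers $q_i(z)$ such that
$$
g(z)=\sum_iq_i(z)\varphi^\vep_i(z),\qquad\sum_i|q_i(z)|^2\le C^2.
$$
By Cramer's rule, the functions $q_i$ are holomorphic outside the zero set of $D_\vep$. By the Riemann extension theorem, they extend from there to functions in $H^\infty(\Omega)$ of norm at most $C$. For these extensions, $g=\sum_iq_i\varphi_i^\vep$ in $\Omega$ by continuity. Since $\sum_iq_i\varphi_i\in M$, we obtain
$$
|(g,y_j)|=\vep\Big|\sum_i(q_ihe_i,y_j)\Big|\le\vep kCC_0\|h\|\,\|y_j\|.
$$
Now Proposition \ref{key} gives $\delta(\mathbf f^\vep,\mathbf y)=O(\vep)$. By the triangle inequality, $\delta(\mathbf f,\mathbf y)=O(\vep)$, and so $\delta(\mathbf f,\mathbf y)=0$.

For $n=\infty$ every submodule is countably generated, since $\hh\otimes\ell^2$ is separable. This gives the last assertion.
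\end{proof}

\begin{proof}[Proof of Corollary \ref{index}]
A closed shift invariant subspace $M\subset A^2\otimes\co^n$ is a submodule, because every $q\in H^\infty(\D)$ is a bounded pointwise limit of polynomials. It is generated by $M\ominus zM$. This is the theorem of Aleman, Richter and Sundberg \cite{ars} for $n=1$, and it follows from the wandering subspace theorem of Shimorin \cite{sh2} for all $n$. So the condition $\dim(M\ominus zM)\le n$ is sufficient by Theorem \ref{several}.

Conversely, let $n<\infty$, and denote by $S$ the multiplication by $z$. It is injective and Fredholm of index $-n$, and $S^*S\ge\frac12I$. If $P$ is the projection onto an invariant subspace $N$, then the projection onto $N\ominus zN$ is
$$
W(P)=P-SP(PS^*SP+I-P)^{-1}PS^*.
$$
The inverse in this formula has norm at most $2$. So $P_{Z_j}\to\Pi_M$ implies that $W(P_{Z_j})\to W(\Pi_M)$ strongly. Each $I(Z_j)$ has finite codimension, so the restriction of $S$ to it has index $-n$, and $W(P_{Z_j})$ has rank $n$. Hence $W(\Pi_M)$ has rank at most $n$.
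\end{proof}

\section{Proof of Theorem \ref{parseval}}
\label{secparseval}

We regard $H$ as a space of functions on $X=\NN$, putting $f(n)=(f,\tilde x_n)$. Then $I(Z)=\{\tilde x_n:n\in Z\}^\perp$. Let $E_N=\spa\{x_1,\dots,x_N\}$. The implication (iv)$\Longrightarrow$(i) is immediate from the definition.

\subsection{Implication (i)$\Longrightarrow$(ii)}

Fix $u\in H$. For $Z\subset\NN$ put $Z_N=Z\cap[1,N]$ and
$$
d_N(Z)=\|P_{Z_N}u\|^2-\|\Pi_{E_N\cap I(Z_N)}u\|^2.
$$
The subspaces $I(Z_N)$ decrease to $I(Z)$. The subspaces
$$
E_N\cap I(Z_N)=\spa\{x_n:\ n\le N,\ n\notin Z\}
$$
increase, and by \eqref{strong} their union is dense in $I(Z)$. So $d_N(Z)$ decreases to $0$ for every $Z$.

The function $d_N$ depends only on $Z_N$, and hence it is continuous on the compact space $\{0,1\}^\NN$ of all subsets of $\NN$. By Dini's theorem, $\max_Zd_N(Z)\to0$. Let $w^{(N)}$ be the weight equal to $w_n$ for $n\le N$ and to $0$ for $n>N$. Subtracting \eqref{dom} from \eqref{mean}, we get
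\begin{equation}
\label{gap}
\Phi_H(w^{(N)},u)-\Phi_{E_N}(w^{(N)},u)\le\max_Zd_N(Z)\to0,\qquad N\to\infty.
\end{equation}

Let $L$ be the closed span of the vectors $x_n$ in $H_w$. Let $a\in H_w$ represent the functional $g\mapsto(g,u)$ on $H_w$, and let $a'$ be the orthogonal projection of $a$ onto $L$ in $H_w$. Then $\|a\|_w^2$ and $\|a'\|_w^2$ are the suprema of $2\rea(g,u)-\|g\|_w^2$ over $H_w$ and over $L$, respectively. Since $g(n)=0$ for $g\in E_N$ and $n>N$, we have
$$
\Phi_{E_N}(w^{(N)},u)\le\|a'\|_w^2\le\|a\|_w^2\le\Phi_H(w^{(N)},u).
$$
By \eqref{gap}, $a\in L$. Thus a vector $g\in H_w$ which is orthogonal to $L$ in $H_w$ satisfies $(g,u)=0$. As $u$ is arbitrary, $g=0$, and so $L=H_w$.

\subsection{Implication (ii)$\Longrightarrow$(iii)}

Put $\beta_n=(x_n,h)$ and suppose that $\sum_n|f(n)\beta_n|<\infty$. We choose $w_n>0$ so that
$$
\sum_nw_n|f(n)|^2<\infty,\qquad\sum_n\frac{|\beta_n|^2}{w_n}<\infty.
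$$
To do this, take $w_n=|\beta_n/f(n)|$ if $f(n)\beta_n\ne0$. For the remaining $n$, take $w_n$ sufficiently large if $f(n)=0$, and sufficiently small otherwise.

Then $f\in H_w$, and the functional
$$
g\mapsto(g,h)-\sum_ng(n)\beta_n
$$
is continuous on $H_w$. It vanishes at every $x_n$. By (ii), it vanishes at $f$.

\subsection{Implication (iii)$\Longrightarrow$(iv)}

The finite sums in (iv) form a convex set. If $f$ is not in its closure, then by the Hahn--Banach theorem there is $h\in H$ such that
$$
\rea(f,h)>\sup_{|c_n|\le1}\rea\sum_nc_nf(n)(x_n,h)=\sum_n|f(n)(x_n,h)|.
$$
Hence the series in (iii) converges absolutely, and its sum differs from $(f,h)$. This contradicts (iii).
\qed

\begin{thebibliography}{99}

\bibitem{abbh} A. Aleman, A. Baranov, Yu. Belov, H. Hedenmalm, Backward shift and nearly invariant subspaces of Fock-type spaces, {\it Int. Math. Res. Not.} (2022).

\bibitem{arr} A. Aleman, S. Richter, W. T. Ross, Pseudocontinuations and the backward shift, {\it Indiana Univ. Math. J.} {\bf 47} (1998), 223--276.

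\bibitem{ars} A. Aleman, S. Richter, C. Sundberg, Beurling's theorem for the Bergman space, {\it Acta Math.} {\bf 177} (1996), 275--310.

\bibitem{abfp} C. Apostol, H. Bercovici, C. Foia\c{s}, C. Pearcy, Invariant subspaces, dilation theory, and the structure of the predual of a dual algebra, I, {\it J. Funct. Anal.} {\bf 63} (1985), 369--404.

\bibitem{bbb1} A. Baranov, Yu. Belov, A. Borichev, Hereditary completeness for systems of exponentials and reproducing kernels, {\it Adv. Math.} {\bf 235} (2013), 525--554.

\bibitem{bbb2} A. Baranov, Yu. Belov, A. Borichev, Spectral synthesis in de Branges spaces, {\it Geom. Funct. Anal.} {\bf 25} (2015), 417--452; arXiv:1309.6915.

\bibitem{bbk} A. Baranov, Yu. Belov, A. Kulikov, Spectral synthesis for exponentials and logarithmic length, arXiv:2010.13201.

\bibitem{bw} A. Baranov, H. Woracek, Majorization in de Branges spaces I. Representability of subspaces, {\it J. Funct. Anal.} {\bf 258} (2010), 2601--2636.

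\bibitem{by} A. Baranov, D. Yakubovich, Completeness and spectral synthesis of nonselfadjoint one-dimensional perturbations of selfadjoint operators, {\it Adv. Math.} {\bf 302} (2016), 740--798; arXiv:1212.5965.

\bibitem{dkm} M. Derezi\'nski, R. Khanna, M. W. Mahoney, Improved guarantees and a multiple-descent curve for column subset selection and the Nystr\"om method, {\it Advances in Neural Information Processing Systems} {\bf 33} (2020).

\bibitem{dss} R. G. Douglas, H. S. Shapiro, A. L. Shields, Cyclic vectors and invariant subspaces for the backward shift operator, {\it Ann. Inst. Fourier} {\bf 20} (1970), 37--76.

\bibitem{fan} K. Fan, Minimax theorems, {\it Proc. Nat. Acad. Sci. USA} {\bf 39} (1953), 42--47.

\bibitem{klp} A. Katavolos, M. Lambrou, M. Papadakis, On some algebras diagonalized by $M$-bases of $\ell^2$, {\it Integral Equations Operator Theory} {\bf 17} (1993), 68--94.

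\bibitem{lyons} R. Lyons, Determinantal probability measures, {\it Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 98} (2003), 167--212.

\bibitem{markus} A. S. Markus, The problem of spectral synthesis for operators with point spectrum, {\it Math. USSR-Izv.} {\bf 4} (1970), 670--696.

\bibitem{nik} N. K. Nikolski, Two problems on spectral synthesis, in: {\it Linear and Complex Analysis Problem Book}, Lecture Notes in Math. {\bf 1043}, Springer, 1984.

\bibitem{richter} S. Richter, Invariant subspaces in Banach spaces of analytic functions, {\it Trans. Amer. Math. Soc.} {\bf 304} (1987), 585--616.

\bibitem{sh1} S. Shimorin, Approximate spectral synthesis in the Bergman space, {\it Duke Math. J.} {\bf 101} (2000), 1--39.

\bibitem{sh2} S. Shimorin, Wold-type decompositions and wandering subspaces for operators close to isometries, {\it J. Reine Angew. Math.} {\bf 531} (2001), 147--189.

\end{thebibliography}

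\end{document}
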